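\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sph}{\mathbb S}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Dg}{\mathcal D^{\mathrm{gr}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\infl}{infl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\title{Equivariant Spectra from Algebraic Varieties}
\author{Claude}
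\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Equivariant Cohomology Theories and Algebra}

Let $K$ be a compact Lie group. Cohomology theories on $K$-spaces are represented by the objects of $\Sp^K$, the category of genuine $K$-spectra. One would like to describe this category, together with its smash product, in terms that make no reference to topology. Barnes's thesis \cite{Bar08} pursues this aim for rational theories, using categories of chain complexes. Models of that kind cannot exist integrally, even when $K$ is trivial.

We show that if one uses algebraic varieties in place of chain complexes, then every compact Lie group has a monoidal model with no primes inverted. Let $\mathbf K$ be the real algebraic group whose coordinate ring consists of the real representative functions on $K$, so that $\mathbf K(\R)=K$. Let $\SH^{\mathbf K}(\R)$ be Hoyois's category of motivic spectra, which is built from smooth real $\mathbf K$-varieties. Let $\rho\colon S^0\to\Gm$ be the map given by $-1$.

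\begin{main}\label{A}
For every compact Lie group $K$, taking real points induces a symmetric monoidal equivalence
\[
\SH^{\mathbf K}(\R)[\rho^{-1}]\big/\langle\text{varieties with no real points}\rangle\ \simeq\ \Sp^K .
\]
If $2$ is inverted on both sides, then the inversion of $\rho$ can be omitted.
\end{main}

In particular, a rational $K$-equivariant cohomology theory is the same thing as a rational motivic cohomology theory on real $\mathbf K$-varieties which vanishes on the varieties with no real points.

\subsection{Existing Work}

Chain complex models for rational $K$-spectra have been constructed for finite groups (see \cite{Bar08}), for $O(2)$ \cite{Gr98,Bar17}, for tori \cite{GS} and for a range of groups of rank at most two (see \cite{Gr26}). Greenlees has conjectured that they exist for all $K$.

For the trivial group, Bachmann proved that $\SH(\R)[\rho^{-1}]$ is the category of spectra \cite{Ba18}. He also proved that $p$-complete \'etale motivic spectra over $\C$ are $p$-complete spectra \cite{Ba21}. We use both theorems and extend them to all compact Lie groups. The closest equivariant result known to us is that of Allen and Piessevaux \cite{AP}. For a finite abelian group, they describe a $p$-complete cellular part of the equivariant motivic category over $\C$ as a deformation of equivariant spectra.

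Several ideas in the proof come from elsewhere. The foundations are those of Hoyois \cite{Ho17}. Realisation with its action of complex conjugation is studied in \cite{HO}, and the use of modules over the ring representing a realisation goes back at least to \cite{Dr}. For finite groups, motivic geometric fixed points are due to Gepner and Heller \cite{GH}. Lemma \ref{retract} is a real form of a result of Luna \cite{Lu}. The use of Galois conjugation to produce symmetries in topology is due to Sullivan \cite{Su}.

\subsection{Contents of this Paper}

\subsubsection*{The Comparison}

Let $W=\mathrm{Gal}(\C/\R)$. We treat real and complex varieties together by considering a compact Lie group $\Gamma$ with a homomorphism $\Gamma\to W$. It acts on complex varieties, and the homomorphism records which elements act conjugate-linearly. This gives a motivic category $\SH^\Gamma$. Every reductive group over $\R$ or $\C$, connected or not, is covered by this construction. Our main theorem says that the difference between $\SH^\Gamma$ and $\Sp^\Gamma$ does not depend on $\Gamma$.

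\begin{main}\label{B}
Taking complex points induces a symmetric monoidal equivalence
\[
\SH^\Gamma\otimes_{\SH(\R)}\Sp^W\ \simeq\ \Sp^\Gamma .
\]
In particular, if $K$ is a compact Lie group with complexification $G$, then
\[
\SH^G(\C)\otimes_{\SH(\C)}\Sp\ \simeq\ \Sp^K .
\]
\end{main}

The difficulty is that varieties, unlike manifolds, are not built from orbits. Stabilisers need not be reductive, and principal bundles need not be locally trivial for the Nisnevich topology. We show that after the base change a motivic spectrum is nevertheless detected by its geometric fixed points and its restrictions to proper subgroups.

\subsubsection*{The Real Case}

Theorem \ref{A} comes from the following result. Let $\delta$ be the sign representation of $W$ and let $a\colon S^0\to S^\delta$ be the inclusion.

\begin{main}\label{C}
There is a symmetric monoidal equivalence $\SH^\Gamma[\rho^{-1}]\simeq\Sp^\Gamma[a^{-1}]$.
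\end{main}

For $\Gamma=O(2)$ the right hand side is the integral form of the category of dihedral spectra of \cite{Bar08}. The theorem identifies it with $\SH^{\Gm}(\R)[\rho^{-1}]$.

\subsubsection*{The $p$-Complete Case}

Let $\SH^G_{\mathrm{et},p}$ be obtained from $\SH^G(\C)$ by completing at a prime $p$ and imposing \'etale hyperdescent on varieties with trivial action (Definition \ref{etale}). For $\sigma\in\mathrm{Aut}(\C)$, let $K^\sigma$ be a maximal compact subgroup of the conjugate group $G^\sigma$.

\begin{main}\label{D}
There is a symmetric monoidal equivalence $\SH^G_{\mathrm{et},p}\simeq(\Sp^K)^\wedge_p$. Hence each $\sigma$ gives a symmetric monoidal equivalence
\[
(\Sp^K)^\wedge_p\ \simeq\ (\Sp^{K^\sigma})^\wedge_p
\]
which takes $X(\C)_+$ to $X^\sigma(\C)_+$ for every smooth $G$-variety $X$. If $G$ is defined over $k\subseteq\C$, then these form an action of the discrete group $\mathrm{Aut}(\C/k)$ on $(\Sp^K)^\wedge_p$.
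\end{main}

For connected $K$ one can take $k=\Q$. In Example \ref{conjugate} we give two non-isomorphic groups whose categories of $p$-complete spectra are monoidally equivalent at every prime.

\subsubsection*{The Rational Case}

The method of \cite{Bar08} depends on showing that the endomorphism ringoid of a set of generators is formal. Theorem \ref{weights} puts a weight grading on rational $K$-spectra for every $K$ and deduces a general criterion for formality. Our models are large categories, and we do not claim to derive the small abelian models of Greenlees's conjecture from them.

\subsection{Organisation of the Paper}

Section 2 sets up the categories and the realisation functor. Section 3 treats geometric fixed points. Sections 4 and 5 contain the main new work, a descent theorem and a detection theorem. We prove Theorem \ref{B} in Section 6 and deduce the other results in Section 7.

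We work with $\infty$-categories. Between stable categories, a \textbf{monoidal functor} is a symmetric monoidal functor that preserves colimits. Relative tensor products are taken in presentable categories. Subgroups are closed.

\section{Equivariant Motivic Spectra}

This section collects known results in the form we need and constructs the realisation functor.

\subsection{Varieties with Involution}

\begin{definition}
An \textbf{augmented group} is a compact Lie group $\Gamma$ with a continuous homomorphism $\varepsilon\colon\Gamma\to W$. We write $K$ for its kernel, and we give subgroups the restricted augmentation.

A \textbf{representation} is a finite dimensional complex vector space with a continuous action of $\Gamma$, in which $K$ acts linearly and the other elements act conjugate-linearly. A \textbf{$\Gamma$-variety} is an invariant locally closed subscheme of $\mathbb P(V)$ for a representation $V$. It need not be reduced or irreducible. Maps are equivariant morphisms of $\C$-schemes.
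\end{definition}

\begin{example}
If $\varepsilon$ is trivial, a $\Gamma$-variety is a linearised quasi-projective scheme with an action of the complexification $K_\C$.

If $\Gamma=K\rtimes W$, it is such a scheme with a compatible conjugate-linear map of order two. This is an object of a skewed category in the sense of \cite{Bar08}. By Galois descent it is a real variety with an action of the corresponding real form of $K_\C$. For $K\times W$ this form is $\mathbf K$, and for $O(2)=SO(2)\rtimes W$ it is $\Gm$.
\end{example}

Let $\gamma\in\Gamma$ act on $K_\C$ by the holomorphic or antiholomorphic extension of conjugation, according to $\varepsilon(\gamma)$. Put $\Gamma_\C=(K_\C\rtimes\Gamma)/K$. This is a real Lie group with maximal compact subgroup $\Gamma$, and it acts on every $\Gamma$-variety. For $\Lambda\leqslant\Gamma$ we have a smooth affine $\Gamma$-variety
\[
O_\Lambda=\Gamma_\C/\Lambda_\C .
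\]
It consists of $K_\C/(\Lambda\cap K)_\C$, together with a conjugate copy when $\varepsilon(\Lambda)\neq\varepsilon(\Gamma)$.

\begin{lemma}\label{orbits}
\begin{enumerate}
\item The functor $Y\mapsto\Gamma_\C\times_{\Lambda_\C}Y$ is an equivalence from $\Lambda$-varieties to $\Gamma$-varieties over $O_\Lambda$.
\item The inclusion $\Gamma\times_\Lambda Y(\C)\to\Gamma_\C\times_{\Lambda_\C}Y(\C)$ is a $\Gamma$-homotopy equivalence.
\item A reduced affine $\Gamma$-variety on which $\Gamma_\C$ acts transitively is isomorphic to $O_\Lambda$, where $\Lambda$ is the isotropy group in $\Gamma$ of one of its points.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is descent, the inverse being the fibre over the identity coset. Quasi-projectivity is preserved because every representation of $\Lambda$ is a summand of one restricted from $\Gamma$.

For the second, let $\mathfrak m$ be the complement of the Lie algebra of $\Lambda$ in that of $\Gamma$, for an invariant inner product. Mostow's decomposition \cite{Mo} says that $(\gamma,\xi,l)\mapsto\gamma\exp(\xi)l$ is a diffeomorphism $\Gamma\times_\Lambda(i\mathfrak m\times\Lambda_\C)\to\Gamma_\C$. (The statement for $K$ and $\Lambda\cap K$ implies this one by translation.) Thus the target of our inclusion is $\Gamma\times_\Lambda(i\mathfrak m\times Y(\C))$, and we contract $i\mathfrak m$.

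For the third, let $L\leqslant\Gamma_\C$ be the stabiliser of a point. The group $L\cap K_\C$ is reductive by Matsushima's theorem \cite{Ma}. Choose a maximal compact subgroup $\Lambda$ of $L$. After moving the point we may assume $\Lambda\leqslant\Gamma$, so $\Lambda=L\cap\Gamma$. Now $\Lambda$ meets every component of $L$, and $\Lambda\cap K$ is maximal compact in $L\cap K_\C$. Hence $L=\Lambda_\C$.
\end{proof}

\subsection{The Categories $\SH^\Gamma(X)$}

Let $X$ be a $\Gamma$-variety. The category $\mathrm H^\Gamma(X)$ consists of those presheaves of spaces on smooth $\Gamma$-varieties over $X$ which satisfy Nisnevich excision and invert the projections of torsors under $\Gamma$-vector bundles. We obtain $\SH^\Gamma(X)$ by passing to pointed objects and inverting the spheres $S^V=V/(V-0)$.

This construction has a universal property \cite{Ro}, \cite[Section 6]{Ho17}. To give a monoidal functor out of $\SH^\Gamma(X)$ is to give a symmetric monoidal functor on smooth varieties which satisfies excision, inverts these projections and makes the spheres invertible.

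We write $\SH^\Gamma$ when $X$ is a point. For a real variety $S$, the category $\SH^W(S_\C)$ is the usual $\SH(S)$. Homomorphisms over $W$ give restriction and inflation functors, and $\varepsilon$ makes $\SH^\Gamma$ an algebra over $\SH(\R)$.

\begin{theorem}\label{facts}
\begin{enumerate}
\item The category $\SH^\Gamma(X)$ is stable. The objects $S^{-V}\wedge Y_+$, with $Y$ affine and smooth over $X$, are compact generators.
\item A map $f$ of $\Gamma$-varieties gives a monoidal functor $f^*$. If $f$ is smooth, then $f^*$ has a left adjoint $f_\sharp$ satisfying the projection formula.
\item Every $X$ has a vector bundle torsor $f\colon X'\to X$ with $X'$ affine, and $f^*$ is fully faithful.
\item An object of $\SH^\Gamma(X)$ is zero if it vanishes on an invariant closed subscheme and on its complement.
\item If $Z\subseteq Y$ is a closed pair of smooth $\Gamma$-varieties with normal bundle $\nu$, then $Y/(Y-Z)\simeq\nu/(\nu-Z)$, compatibly with the maps from $Z_+$.
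\item If $U\to X$ is finite \'etale, then $U_+$ is dualisable. The category $\SH(\R)$ is generated by dualisable objects.
\end{enumerate}
\end{theorem}

\begin{proof}
Embed $\Gamma$ in $O(n)\times W$ over $W$. By Lemma \ref{orbits}(1) and Galois descent, $\Gamma$-varieties are the equivariantly quasi-projective schemes over an affine homogeneous space for the real algebraic group $O_n$. This group is linearly reductive, so \cite[Sections 2, 3, 4 and 6]{Ho17} applies. It gives everything but the last sentence, which is in \cite{Ri}.
\end{proof}

Under Lemma \ref{orbits}(1), restriction $\SH^\Gamma\to\SH^\Lambda$ is pullback to $O_\Lambda$.

\subsection{Realisation}

\begin{proposition}\label{real}
There is a monoidal functor $\re\colon\SH^\Gamma\to\Sp^\Gamma$ with $\re(X_+)=\Sigma^\infty X(\C)_+$. It commutes with restriction and inflation. Its right adjoint $R$ preserves colimits, detects equivalences and commutes with restriction to subgroups.
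\end{proposition}

\begin{proof}
For smooth $X$ the space $X(\C)$ is a smooth $\Gamma$-manifold, and so a $\Gamma$-CW complex \cite{Il}. The functor $X\mapsto X(\C)$ preserves products. A vector bundle torsor has a continuous equivariant section, by a partition of unity and averaging, and so becomes a homotopy equivalence. The object $S^V$ becomes a representation sphere.

Take a Nisnevich square, given by an open $U\subseteq X$ and an \'etale $X'\to X$, and pass to the fixed points of a subgroup. We obtain a local homeomorphism of manifolds $M'\to M$ which is a homeomorphism over a closed set $Z$. The section over $Z$ extends to an open neighbourhood $T$. Both $M$ and $M'$ are then obtained from the complement of $Z$ by attaching $T$ along $T-Z$. So the square is a homotopy pushout. The universal property now gives $\re$ and its compatibilities.

Embed a smooth affine $X$ as a closed subvariety of a representation. The square of an invariant norm is a proper real polynomial function on $X(\C)$, so it has finitely many critical values. Hence $X(\C)$ deformation retracts onto a compact $\Gamma$-manifold with boundary, which is a finite $\Gamma$-CW complex \cite{Il}. Thus $\re$ preserves compact objects and $R$ preserves colimits. By Lemma \ref{orbits}(2), $\re(O_{\Lambda+})\simeq\Gamma/\Lambda_+$. These objects generate $\Sp^\Gamma$, so $R$ detects equivalences.

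Finally, let $q$ be the map from $O_\Lambda$ to a point. Passing to left adjoints, the map $\res R\to R\res$ is an equivalence if
\[
\Gamma_+\wedge_\Lambda\re E\longrightarrow\re(q_\sharp E)
\]
is an equivalence for all $E\in\SH^\Lambda$. It suffices to take $E=S^{-V}\wedge Y_+$ with $V$ a representation of $\Gamma$. The projection formulas reduce this to $E=Y_+$, which is Lemma \ref{orbits}(2).
\end{proof}

\begin{definition}
The \textbf{Betti ring} is the commutative ring $B=R\,\sph\in\SH(\R)$, where $\sph$ is the unit of $\Sp^W$. We also write $B$ for its image in any $\SH^\Gamma(X)$.
\end{definition}

\section{Geometric Fixed Points}

We identify the part of $\SH^\Gamma$ which sees only $K$-fixed points. For finite groups this is done in \cite{GH}, and the idea here is the same.

Choose representations $V_1\subseteq V_2\subseteq\cdots$ with $V_n^K=0$, whose union contains infinitely many copies of every irreducible representation with no $K$-fixed vectors. Define $A=\colim_nS^{V_n}$, so that there is a cofibre sequence
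\begin{equation}\label{cof}
\colim_n\,(V_n-0)_+\longrightarrow\sph\longrightarrow A .
\end{equation}

Suppose that $V^K=0$ and that a smooth $Y$ has a map $f\colon Y\to V-0$. The zero map is $\mathbb A^1$-homotopic to $f$ in $V$, so $Y_+\to Y_+\wedge S^V$ is null. Hence
\begin{equation}\label{kill}
A\wedge Y_+=0 .
\end{equation}
In particular $A$ kills the first term of \eqref{cof}. So $A$ is an idempotent ring, and $A$-modules form a full subcategory of $\SH^\Gamma$.

\begin{proposition}\label{geom}
Inflation followed by smashing with $A$, or with $\re A$, gives equivalences
\[
\SH^{\Gamma/K}\simeq A\text{-}\mathrm{mod},\qquad
\Sp^{\Gamma/K}\simeq(\re A)\text{-}\mathrm{mod}.
\]
They commute with realisation.
\end{proposition}

\begin{proof}
The spectrum $\re A$ is $\widetilde E\mathcal F$, for $\mathcal F$ the family of subgroups which do not contain $K$. So the second equivalence is \cite[II.9]{LMS}. The last sentence holds because $\re$ is monoidal and commutes with inflation.

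Since $K_\C$ is linearly reductive, the functor $X\mapsto X^K$ preserves smooth varieties, Nisnevich squares and vector bundle torsors. It also preserves products and takes $S^V$ to $S^{V^K}$. It therefore induces a monoidal functor $\Phi\colon\SH^\Gamma\to\SH^{\Gamma/K}$ with $\Phi\infl\simeq\mathrm{id}$, and $\Phi$ inverts $\sph\to A$. It remains to show that $A\wedge\infl\Phi(-)\simeq A\wedge(-)$. By the universal property it suffices to show that
\[
A\wedge X^K_+\longrightarrow A\wedge X_+
\]
is an equivalence for smooth $X$. By Theorem \ref{facts}(3) we may assume $X$ affine.

The ideal of $X^K$ is generated by the non-trivial $K$-isotypic components of the coordinate ring. It is thus generated by a subrepresentation $P$ with $P^K=0$. So $X-X^K$ maps to $P^*-0$ and is killed by $A$, by \eqref{kill}. The same argument applies to the total space of the normal bundle $\nu$, which is affine with fixed locus $X^K$. Using Theorem \ref{facts}(5) we obtain
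\[
A\wedge X_+\simeq A\wedge X/(X-X^K)\simeq A\wedge\nu/(\nu-X^K)\simeq A\wedge\nu_+\simeq A\wedge X^K_+ ,
\]
compatibly with the maps from $X^K_+$.
\end{proof}

\section{Descent for $B$-Modules}

Motivic spectra do not satisfy \'etale descent. We show that the vanishing of a $B$-module can nevertheless be tested on any cover through which all real and complex points lift. The reason is a nilpotence statement, which duality allows us to check in topology.

\begin{lemma}\label{nil}
Let $S$ be a smooth real variety. Let $U\to S$ be finite \'etale, surjective, and surjective on real points. Form the cofibre sequence $U_+\to\sph\xrightarrow{c}C$ in $\SH(S)$. Then for some $n$ the map $B\wedge c^{\wedge n}\colon B\to B\wedge C^{\wedge n}$ is null as a map of $B$-modules.
\end{lemma}

\begin{proof}
For a $W$-invariant open set $T\subseteq S(\C)$, consider the functor
\[
Y\longmapsto\Sigma^\infty\big(Y(\C)\times_{S(\C)}T\big)_+\in\Sp^W
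\]
on smooth varieties over $S$. As in Proposition \ref{real}, it is homotopy invariant and satisfies excision. It is also linear for products with smooth real varieties. By construction $\SH(S)=\mathrm H(S)\otimes_{\mathrm H(\R)}\SH(\R)$. So our functor extends to a colimit-preserving $\SH(\R)$-linear functor $\re_T\colon\SH(S)\to\Sp^W$, and linear natural transformations extend likewise. If $q\colon S\to\Spec\R$ is the structure map, then $\re_{S(\C)}=\re q_\sharp$.

Call $T$ \emph{good} if the covering $U(\C)\to S(\C)$ has an equivariant section over $T$. Such a section gives a natural splitting of $\re_T(U_+\wedge D)\to\re_T(D)$. So $\re_T(c\wedge D)$ is null for every $D\in\SH(S)$.

We claim that $\re_T(c^{\wedge m}\wedge D)$ is null whenever $T$ is a union of $m$ good sets. For $m\geqslant2$ write $T=T'\cup T''$, with $T'$ a union of $m-1$ good sets and $T''$ good. There is a natural cofibre sequence
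\[
\re_{T'}\vee\re_{T''}\longrightarrow\re_T\longrightarrow\Sigma\re_{T'\cap T''} .
\]
Since $T'\cap T''$ is good, the map $\re_T(D)\to\re_T(C\wedge D)$ lifts to the first term. By induction, a further $m-1$ copies of $c$ kill that term. This proves the claim.

Every point has a good neighbourhood. At a real point, take the local section through a real lift. At any other point, take a local section and its conjugate. The space $S(\C)/W$ is paracompact and finite dimensional. So the resulting cover has a refinement consisting of finitely many families of pairwise disjoint open sets. A disjoint union of good sets is good, so $S(\C)$ is a union of $n$ good sets for some $n$.

Let $D$ be the dual of $C^{\wedge n}$, which exists by Theorem \ref{facts}(6). We must show that $\sph\to B\wedge C^{\wedge n}$ is null. By duality this map corresponds to the composite
\[
D\xrightarrow{\ c^{\wedge n}\wedge D\ }C^{\wedge n}\wedge D\xrightarrow{\ \mathrm{ev}\ }\sph\longrightarrow B .
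\]
For $E\in\SH(S)$ there are natural isomorphisms
\[
[E,B]\cong[q_\sharp E,R\,\sph]\cong[\re_{S(\C)}E,\sph]^W .
\]
The first map of the composite becomes null under $\re_{S(\C)}$. Hence the composite is null.
\end{proof}

Let $X$ be a $\Gamma$-variety with an invariant map of $\R$-schemes to a real variety $S$. For a real variety $M$ over $S$, write $X_M$ for the $\Gamma$-variety $X\times_SM$. On smooth $M\to S$ this construction induces a monoidal functor $\SH(S)\to\SH^\Gamma(X)$ which takes $B$ to $B$.

\begin{proposition}\label{descent}
Suppose that every closed point of $S$ lifts to a point of $M$ with the same residue field. If a $B$-module $N\in\SH^\Gamma(X)$ vanishes on $X_M$, then $N=0$.
\end{proposition}

\begin{proof}
By Theorem \ref{facts}(4) and Noetherian induction, we may replace $S$ by any non-empty open subscheme of $S_{\mathrm{red}}$. So let $S$ be smooth and integral. Replacing $M$ by a disjoint union of open subschemes, we may assume that it is affine.

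The surjection $M(\R)\to S(\R)$ has a semialgebraic section \cite[Chapter 6]{vdD}. The image of the section has dimension at most $\dim S$, and so does its Zariski closure \cite[Section 2.8]{BCR}. The map $M\to S$ is dominant, so we can also choose a closed point of its generic fibre. Let $U\subseteq M$ be the union of the closure of this point with the Zariski closure above, with the reduced structure.

The generic fibre of $U\to S$ is finite, reduced and non-empty. After shrinking $S$, the map $U\to S$ is therefore finite \'etale and surjective. It is surjective on real points by construction, so Lemma \ref{nil} applies.

Since $N$ vanishes on $X_U$, the projection formula gives $N\wedge(X_U)_+=0$. Thus $N\wedge c^{\wedge n}$ is an equivalence for every $n$. It is also $N\wedge_B(B\wedge c^{\wedge n})$, which is null for some $n$. Hence $N=0$.
\end{proof}

\section{Closed Orbits}

We show that an affine $\Gamma$-variety maps to a finite union of orbits $O_\Lambda$ after a cover of the kind just considered. This allows us to avoid any study of the orbits which are not closed. The main result is Theorem \ref{detect}.

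Let $X=\Spec\mathcal A$ be an affine $\Gamma$-variety and let $S=\Spec\mathcal A^\Gamma$. By Hilbert's finiteness theorem $S$ is a real variety, and $\Hom^\Gamma(P,\mathcal A)$ is a finitely generated $\mathcal A^\Gamma$-module for each representation $P$. By averaging, $\Hom^\Gamma(P,-)$ is exact and commutes with base change over $\mathcal A^\Gamma$.

For each $\Lambda$, fix a presentation of the coordinate ring of $O_\Lambda$ as $\Sym(P_\Lambda)/(Q_\Lambda)$, where $P_\Lambda$ and $Q_\Lambda\subseteq\Sym(P_\Lambda)$ are representations.

\begin{lemma}\label{retract}
For each closed point $s\in S$ there is a map of $\Gamma$-varieties $X_s\to O_\Lambda$, where $\Lambda$ is the isotropy group in $\Gamma$ of a point of $X(\C)$.
\end{lemma}

\begin{proof}
Write $X_s=\Spec\mathcal A_s$. The ring $\mathcal A_s^\Gamma$ is the residue field of $s$. So an invariant ideal is proper exactly when it has no non-zero invariants, and there is a largest proper invariant ideal $I$. It defines a reduced closed orbit, which is some $O_\Lambda$ as required, by Lemma \ref{orbits}(3). We construct a retraction onto this orbit.

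By Krull's intersection theorem, the annihilator of $\bigcap_nI^n$ meets $1+I$. It is an invariant ideal not contained in $I$, so $\bigcap_nI^n=0$. The space $\Hom^\Gamma(Q_\Lambda,\mathcal A_s)$ is finite dimensional, so $\Hom^\Gamma(Q_\Lambda,I^n)=0$ for some $n$.

We lift the identity of $\mathcal A_s/I$ successively to equivariant algebra maps $\mathcal A_s/I\to\mathcal A_s/I^j$. At each step the lifts form a non-empty invariant affine subspace of $\Hom(P_\Lambda,\mathcal A_s/I^j)$, since $O_\Lambda$ is smooth. Averaging gives an equivariant lift.

Now lift $P_\Lambda\to\mathcal A_s/I^n$ to an equivariant linear map $P_\Lambda\to\mathcal A_s$. The induced map on $\Sym(P_\Lambda)$ takes $Q_\Lambda$ into $I^n$, and hence to zero.
\end{proof}

\begin{theorem}\label{detect}
Let $N$ be a $B$-module in $\SH^\Gamma$. If $A\wedge N=0$ and $N$ restricts to zero on every proper subgroup of $\Gamma$, then $N=0$.
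\end{theorem}

\begin{proof}
We show that $N$ vanishes on every $\Gamma$-variety $X$ with $X^K=\emptyset$. Taking $X=V_n-0$ then gives $N\wedge(V_n-0)_+=0$, and \eqref{cof} gives $N\simeq A\wedge N=0$.

By Theorem \ref{facts}(3) we may assume that $X=\Spec\mathcal A$. It embeds in a representation, so only finitely many conjugacy classes of subgroups of $\Gamma$ occur as isotropy groups in $X(\C)$. Let $\Lambda$ run through representatives of these classes. None contains $K$, so each is proper and $N$ vanishes on $O_\Lambda$.

By generic freeness, $S=\Spec\mathcal A^\Gamma$ has a finite stratification by affine varieties over which all the modules $\Hom^\Gamma(P_\Lambda,\mathcal A)$ and $\Hom^\Gamma(Q_\Lambda,\mathcal A)$ are free. By Theorem \ref{facts}(4) we may replace $S$ by one stratum and $X$ by its preimage.

For an $\mathcal A^\Gamma$-algebra $\mathcal T$, extending to $\Sym(P_\Lambda)$ and restricting to $Q_\Lambda$ defines a function
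\[
\Hom^\Gamma(P_\Lambda,\mathcal A)\otimes_{\mathcal A^\Gamma}\mathcal T
\longrightarrow
\Hom^\Gamma(Q_\Lambda,\mathcal A)\otimes_{\mathcal A^\Gamma}\mathcal T .
\]
It is natural in $\mathcal T$, so it is a morphism of affine spaces over $S$. Let $M_\Lambda$ be the preimage of the zero section. The $\mathcal T$-points of $M_\Lambda$ are the equivariant maps $X\times_S\Spec\mathcal T\to O_\Lambda$.

Put $M=\coprod_\Lambda M_\Lambda$. There is a universal map $X_M\to\coprod_\Lambda O_\Lambda$, so $N$ vanishes on $X_M$. Lemma \ref{retract} says that every closed point of $S$ lifts to $M$ with the same residue field. By Proposition \ref{descent}, $N$ vanishes on $X$.
\end{proof}

\section{The Comparison}

We now prove Theorem \ref{B} by induction over subgroups.

The counit $\re B\to\sph$ in $\Sp^W$ gives a ring map $B\to R\,\sph$ in $\SH^\Gamma$. So the adjunction $(\re,R)$ factors through $B$-modules, by way of the monoidal functor $N\mapsto\sph\wedge_{\re B}\re N$.

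\begin{theorem}\label{modules}
For every augmented group $\Gamma$, this functor is an equivalence from $B$-modules in $\SH^\Gamma$ to $\Sp^\Gamma$.
\end{theorem}

\begin{proof}
The right adjoint preserves colimits and detects equivalences, by Proposition \ref{real}. So it suffices to show that the unit is an equivalence on free modules. For $E\in\SH^\Gamma$ this unit is a map of $B$-modules
\[
\eta_E\colon B\wedge E\longrightarrow R\re E .
\]
Since $R$ commutes with restriction, so does $\eta$.

If $\Gamma=W$, then $\eta_E$ is the projection map $R\,\sph\wedge E\to R\re E$. It is an equivalence for dualisable $E$, and hence for all $E$ by Theorem \ref{facts}(6). The case $\Gamma=1$ follows by restriction, because every complex variety $Y$ is a union of components of $Y\otimes_\R\C$. This settles the groups with $K=1$.

Compact Lie groups have no infinite descending chains of subgroups. So in general we may assume the theorem for all proper subgroups of $\Gamma$. Let $N$ be the cofibre of $\eta_E$. It is a $B$-module which restricts to zero on every proper subgroup.

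The object $A$ is a colimit of invertible objects and $R$ preserves colimits. Hence $A\wedge R(-)\simeq R(\re A\wedge-)$, and this identifies $A\wedge\eta_E$ with $\eta_{A\wedge E}$. It also shows that $(\re,R)$ restricts to an adjunction between $A$-modules and $(\re A)$-modules. By Proposition \ref{geom} this is the realisation adjunction for $\Gamma/K$, as an adjunction under the one for $W$. So $\eta_{A\wedge E}$ is an instance of $\eta$ for the group $\Gamma/K\leqslant W$, and is an equivalence. Thus $A\wedge N=0$, and $N=0$ by Theorem \ref{detect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By \cite[Theorem 4.8.4.6]{HA}, the category of $B$-modules in $\SH^\Gamma$ is the tensor product over $\SH(\R)$ of $\SH^\Gamma$ with the category of $B$-modules in $\SH(\R)$. Apply Theorem \ref{modules} to $\Gamma$ and to $W$. When $\varepsilon$ is trivial, argue in the same way over $\SH(\C)$, using the trivial group in place of $W$.
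\end{proof}

\section{The Models}

Each result of this section combines Theorem \ref{B} with a known description of non-equivariant realisation.

\subsection{The Real Case}

\begin{proof}[Proof of Theorem \ref{C}]
The realisation of $\rho$ is the inclusion $\{\pm1\}\subseteq\C^\times$, which is $a$. Geometric fixed points give an equivalence $\Phi^W\colon\Sp^W[a^{-1}]\simeq\Sp$. The composite $\Phi^W\re$ is the functor of real points, and this induces an equivalence $\SH(\R)[\rho^{-1}]\simeq\Sp$ by \cite{Ba18}. So $\SH(\R)[\rho^{-1}]\simeq\Sp^W[a^{-1}]$ as algebras over $\SH(\R)$. Tensoring with $\SH^\Gamma$ and applying Theorem \ref{B} gives the result.
\end{proof}

\begin{example}
For $\Gamma=O(2)$, inverting $a$ is localisation at $S^{\infty\delta}$, the universal space for the cofamily of dihedral subgroups. So $\SH^{\Gm}(\R)_\Q[\rho^{-1}]$ is the dihedral factor in the splitting of rational $O(2)$-spectra of \cite{Bar08}. By \cite{Gr98}, its homotopy category is the category of graded dihedral Mackey functors.
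\end{example}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\Gamma=K\times W$, so that $\SH^\Gamma=\SH^{\mathbf K}(\R)$. The quotient in the statement is by the localising subcategory $\mathcal I$ generated by the objects $S^{-V}\wedge X_+$ with $X(\R)=\emptyset$. This is an ideal.

By \cite[II.9]{LMS}, the functor $\Phi^W\colon\Sp^\Gamma\to\Sp^K$ is the quotient by the localising subcategory generated by the $\Gamma/\Lambda_+$ with $W\nleqslant\Lambda$. It inverts $a$, and $\Phi^W\re(X_+)=\Sigma^\infty X(\R)_+$. So under Theorem \ref{C} the ideal $\mathcal I$ lies in the kernel of $\Phi^W$. Conversely, if $W\nleqslant\Lambda$, then $O_\Lambda(\R)\simeq(\Gamma/\Lambda)^W=\emptyset$ by Lemma \ref{orbits}(2). Hence $\mathcal I$ is the whole kernel, which proves the equivalence.

For the last statement, the Euler characteristic of $(\Spec\C)_+$ in $\SH(\R)$ is the trace form of $\C/\R$ \cite{Ho14}. This is the hyperbolic form $2+\eta\rho$, where $\eta$ is now the Hopf map with the appropriate sign. It becomes zero once $\Spec\C$ is killed. So if $2$ is invertible in the quotient, then so is $\rho$.
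\end{proof}

\subsection{The $p$-Complete Case}

From now on $\Gamma=K$ has trivial augmentation and $G=K_\C$.

\begin{definition}\label{etale}
The category $\SH^G_{\mathrm{et},p}$ is the localisation of $\SH^G(\C)$ at the mod $p$ equivalences and at the maps
\[
E\wedge\colim U_{\bullet+}\longrightarrow E\wedge Y_+ .
\]
Here $E$ is any object, and $U_\bullet\to Y$ is an \'etale hypercover of a smooth complex variety with trivial action.
\end{definition}

\begin{proof}[Proof of Theorem \ref{D}]
Write $\mathcal E$ for the category of Definition \ref{etale} when $G$ is trivial. The rigidity theorem of \cite{Ba21} says that the unit functor $\Sp^\wedge_p\to\mathcal E$ is an equivalence. Realisation takes \'etale hypercovers to homotopy colimits \cite{DI}, so it induces a monoidal functor $\mathcal E\to\Sp^\wedge_p$. This is left inverse to the unit functor, and so is an equivalence. Now Theorem \ref{B} gives
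\[
\SH^G_{\mathrm{et},p}\simeq\SH^G(\C)\otimes_{\SH(\C)}\mathcal E
\simeq\Sp^K\otimes\Sp^\wedge_p\simeq(\Sp^K)^\wedge_p .
\]

Base change along $\sigma$ is an equivalence from $G$-varieties to $G^\sigma$-varieties. It preserves everything used to define $\SH^G_{\mathrm{et},p}$, which gives the second statement. A form of $G$ over $k$ gives an action of $\mathrm{Aut}(\C/k)$ on the ordinary category of smooth $G$-varieties, and hence on $\SH^G_{\mathrm{et},p}$.
\end{proof}

\begin{example}\label{conjugate}
Let $F=SL_5(\mathbb F_{11})$ and let $z$ generate its centre, which has order five. With $\zeta=e^{2\pi i/5}$, put
\[
K_j=(S^1\times F)/\langle(\zeta^j,z^{-1})\rangle,\qquad j=1,2 .
\]
If $\sigma(\zeta)=\zeta^2$, then $K_1^\sigma\cong K_2$. So $(\Sp^{K_1})^\wedge_p$ and $(\Sp^{K_2})^\wedge_p$ are monoidally equivalent for every $p$.

The groups are not isomorphic. An isomorphism would preserve the identity component $S^1$ and the commutator subgroup $F$, so it would take $\zeta$ to $\zeta^{\pm1}$. The automorphisms of $F$ are generated by conjugation in $GL_5(\mathbb F_{11})$ and the inverse transpose, so it would take $z$ to $z^{\pm1}$. But $z=\zeta$ in $K_1$, while $z=\zeta^2$ in $K_2$.
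\end{example}

\subsection{The Rational Case}

Let $\Dg$ be the derived category of rational vector spaces with an additional $\mathbb Z$-grading, called weight. Summing over weights is a monoidal functor $\Dg\to\mathcal D(\Q)$.

\begin{theorem}\label{weights}
There is a monoidal category $\mathcal M^K$ over $\Dg$, through which rational realisation factors, with
\[
\mathcal M^K\otimes_{\Dg}\mathcal D(\Q)\ \simeq\ \Sp^K_\Q .
\]
For compact $E,E'\in\SH^G(\C)$, the groups $[\re E,\re E']^K_n\otimes\Q$ are therefore graded by weight, and weights add under composition and smash product.

Let $\mathcal G$ be a set of compact objects such that, for all $E,E'\in\mathcal G$, the group in degree $n$ is concentrated in weight $n$. Then the rational endomorphism ringoid of $\re\mathcal G$ is quasi-isomorphic to its homology.
\end{theorem}

\begin{proof}
Cirici and Horel \cite{CH} use mixed Hodge theory to lift rational singular chains to a symmetric monoidal functor from complex varieties to $\Dg$. We choose the sign so that $H_2(\mathbb P^1)$ has weight two. Summing over weights detects equivalences and preserves colimits. So this lift is homotopy invariant and satisfies excision. It makes $\mathbb P^1/\infty$ invertible, and so extends to $\SH(\C)$. Put
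\[
\mathcal M^K=\SH^G(\C)\otimes_{\SH(\C)}\Dg .
\]
The equivalence follows from Theorem \ref{B}.

Write $\langle w\rangle$ for the shift in weight. The category $\mathcal D(\Q)$ consists of modules over $\bigoplus_w\Q\langle w\rangle$ in $\Dg$. So $\Sp^K_\Q$ consists of modules over this ring in $\mathcal M^K$. Both functors out of $\SH(\C)$ preserve compact objects, so $E$ remains compact in $\mathcal M^K$. The rational complex of maps from $\re E$ to $\re E'$ is thus
\[
\bigoplus_w\operatorname{map}_{\mathcal M^K}(E,E'\langle-w\rangle),
\]
and this is the weight decomposition.

The endomorphism ringoid is therefore obtained from one enriched over $\Dg$. The objects of $\Dg$ whose weight $n$ part has homology only in degree $n$ form a full subcategory closed under tensor products. This subcategory is the ordinary category of graded vector spaces, included as complexes with zero differential. Under the hypothesis on $\mathcal G$ the ringoid is enriched over it, and so is formal. This is the argument from purity of \cite{CH}.
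\end{proof}

\begin{thebibliography}{Bar08}

\bibitem[AP]{AP} K. Allen and L. Piessevaux, \emph{Synthetic equivariant spectra for finite abelian groups and motivic homotopy theory}, preprint, 2025.

\bibitem[Ba18]{Ba18} T. Bachmann, \emph{Motivic and real \'etale stable homotopy theory}, Compos. Math. 154 (2018).

\bibitem[Ba21]{Ba21} T. Bachmann, \emph{Rigidity in \'etale motivic stable homotopy theory}, Algebr. Geom. Topol. 21 (2021).

\bibitem[Bar08]{Bar08} D. Barnes, \emph{Rational equivariant spectra}, PhD thesis, University of Sheffield, 2008.

\bibitem[Bar17]{Bar17} D. Barnes, \emph{Rational $O(2)$-equivariant spectra}, Homology Homotopy Appl. 19 (2017).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[CH]{CH} J. Cirici and G. Horel, \emph{Mixed Hodge structures and formality of symmetric monoidal functors}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

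\bibitem[Dr]{Dr} B. Drew, \emph{Motivic Hodge modules}, preprint, 2018.

\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem[DI]{DI} D. Dugger and D. Isaksen, \emph{Topological hypercovers and $\mathbb A^1$-realizations}, Math. Z. 246 (2004).

\bibitem[GH]{GH} D. Gepner and J. Heller, \emph{The tom Dieck splitting theorem in equivariant motivic homotopy theory}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[Gr98]{Gr98} J. P. C. Greenlees, \emph{Rational $O(2)$-equivariant cohomology theories}, Fields Inst. Commun. 19 (1998).

\bibitem[Gr26]{Gr26} J. P. C. Greenlees, \emph{Rational $Sp(2)$-equivariant cohomology theories I: dominant subgroups}, arXiv:2604.25005.

\bibitem[GS]{GS} J. P. C. Greenlees and B. Shipley, \emph{An algebraic model for rational torus-equivariant spectra}, J. Topol. 11 (2018).

\bibitem[HO]{HO} J. Heller and K. Ormsby, \emph{Galois equivariance and stable motivic homotopy theory}, Trans. Amer. Math. Soc. 368 (2016).

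\bibitem[Ho14]{Ho14} M. Hoyois, \emph{A quadratic refinement of the Grothendieck--Lefschetz--Verdier trace formula}, Algebr. Geom. Topol. 14 (2014).

\bibitem[Ho17]{Ho17} M. Hoyois, \emph{The six operations in equivariant motivic homotopy theory}, Adv. Math. 305 (2017).

\bibitem[Il]{Il} S. Illman, \emph{The equivariant triangulation theorem for actions of compact Lie groups}, Math. Ann. 262 (1983).

\bibitem[LMS]{LMS} L. G. Lewis, J. P. May and M. Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[Lu]{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[HA]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Ma]{Ma} Y. Matsushima, \emph{Espaces homog\`enes de Stein des groupes de Lie complexes}, Nagoya Math. J. 16 (1960).

\bibitem[Mo]{Mo} G. D. Mostow, \emph{On covariant fiberings of Klein spaces}, Amer. J. Math. 77 (1955).

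\bibitem[Ri]{Ri} J. Riou, \emph{Dualit\'e de Spanier--Whitehead en g\'eom\'etrie alg\'ebrique}, C. R. Math. Acad. Sci. Paris 340 (2005).

\bibitem[Ro]{Ro} M. Robalo, \emph{$K$-theory and the bridge from motives to noncommutative motives}, Adv. Math. 269 (2015).

\bibitem[Su]{Su} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974).

\end{thebibliography}
\end{document}
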